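\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\kb}{\bar\kappa}

\begin{document}
\title[Smooth structures on $\CP^m$]{Smooth Structures and Tangential Homotopy Types of $\CP^m$ for $m\ge 9$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\CP^m$ has at least $\exp((\frac12-o(1))m^{1/3})$ pairwise non-diffeomorphic smooth structures, and that it has an exotic one for every $m\ge10^{21}$. This establishes a conjecture of Hou, Kong and Xu in all but finitely many dimensions. We also extend Kasilingam's diffeomorphism classification from $m\le8$ to $m\le15$. Finally, suppose that $m\ge3$ is not a power of two greater than $16$. We show that some smooth manifold is tangentially homotopy equivalent but not homeomorphic to $\CP^m$ if and only if $m\in\{4,8,9,10,16\}$.
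\end{abstract}
\maketitle

\section{Introduction}

A closed smooth manifold with the homotopy type of $\CP^m$ can be compared with $\CP^m$ up to tangential homotopy equivalence, homeomorphism, or diffeomorphism. Sullivan \cite{Sul} solved the topological problem, and Brumfiel \cite{Bru} related the smooth one to stable cohomotopy. Let $N(m)$ be the number of diffeomorphism classes of smooth manifolds homeomorphic to $\CP^m$. Kasilingam \cite{Kas} showed that $N(m)=8,4,4,4$ for $m=5,6,7,8$.

In higher dimensions, exotic structures were found for $m\equiv1\pmod4$ by Farrell and Jones \cite{FJ}. Further congruence classes come from work of Bauer and Quigley \cite{BQ} and of Basu and Biswas \cite{BB}. Hou, Kong and Xu \cite{HKX} conjecture that $N(m)\ge2$ for all $m\ge4$. They prove this on a set of density one, and in $266$ residue classes modulo $288$. Our first result covers every large $m$.

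\begin{thma}\leavevmode
\begin{enumerate}
\item For every $m\ge10^{21}$ there is an exotic smooth structure on $\CP^m$.
\item $\displaystyle\liminf_{m\to\infty}m^{-1/3}\log N(m)\ge\tfrac12$. In particular $N(m)\to\infty$.
\end{enumerate}
\end{thma}

The idea of using many primes at once is taken from \cite{HKX}, where it is applied to divided $\beta$-elements. We apply it to the products $\beta_1^a\beta_s$, at primes of size about $m^{1/3}$. At those primes the group $\cC(\CP^m)$ of concordance classes of smoothings can be computed exactly (Proposition~\ref{large}).

We next classify the smooth structures in seven further dimensions.

\begin{thmb}
For $9\le m\le15$ the group $\cC(\CP^m)$ and the number $N(m)$ are as follows. Complex conjugation acts by $-1$ on the summand marked with a minus sign, and trivially on the others.
\[
\begin{array}{c|l|c}
m&\cC(\CP^m)&N(m)\\\hline
9&\Z_8^-\oplus\Z_2^2&20\\
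10&\Z_8^-\oplus\Z_4\oplus\Z_2\oplus\Z_3&120\\
11&\Z_8^-\oplus\Z_8\oplus\Z_2^2\oplus\Z_3&480\\
12&\Z_4^-\oplus\Z_2^2&12\\
13&\Z_{12}^-\oplus\Z_2^3&56\\
14&\Z_{12}^-\oplus\Z_2^2&28\\
15&\Z_4^-\oplus\Z_2^2&12
\end{array}
\]
\end{thmb}

Call $m\ge3$ \emph{exceptional} if some closed smooth manifold is tangentially homotopy equivalent but not homeomorphic to $\CP^m$. By \cite[Theorem~C]{Kas}, the exceptional $m\le8$ are $4$ and $8$. For general manifolds this question is governed by Kervaire classes in degrees $2^j-2$; see Brumfiel, Madsen and Milgram \cite{BMM} and Madsen, Taylor and Williams \cite{MTW}. On $\CP^m$ we show that these classes almost always vanish.

\begin{thmc}
Let $m\ge3$.
\begin{enumerate}
\item The smooth manifolds tangentially homotopy equivalent to $\CP^m$ fall into at most two homeomorphism types.
\item Suppose that $m$ is not a power of two greater than $16$. Then $m$ is exceptional if and only if $m\in\{4,8,9,10,16\}$.
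\item For $m=9$ and $m=10$, those not homeomorphic to $\CP^m$ form exactly $16$ and $96$ diffeomorphism classes, respectively.
\end{enumerate}
\end{thmc}

Two questions remain open. We do not prove the conjecture of \cite{HKX} for all $m<10^{21}$. We also do not decide whether $m=2^j\ge32$ is exceptional (see Remark~\ref{open}).

\subsection*{Notation}
\begin{itemize}
\item $S$ is the sphere spectrum, and $\pi_i=\pi_iS$. Cohomology theories are reduced.
\item $P_l^m$ is the suspension spectrum of $\CP^m/\CP^{l-1}$, and $P^m=P^m_1$. We write $\HP_l^m$ similarly. The generator of $H^2$ is $x$, and $C$ is complex conjugation.
\item $\alpha[l]$ is the composite of an element $\alpha$ with the collapse onto a top cell of dimension $2l$.
\item For a spectrum $E$, the map $\partial_m\colon E^0(P_l^m)\to\pi_{2m+1}E$ is composition with the Hopf map.
\item For odd $n=2r+1$, $Z^n$ is the fibre of the projection $\pi\colon P^n\to\HP_1^r$. Its cohomology is $H^*P^n$ modulo the even powers of $x$. For odd $l$ we put $Z_l^n=Z^n/Z^{l-2}$.
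\item \emph{Filtration} means mod $2$ Adams filtration. For a spectrum $X$ we put $\mathcal E^s(X)=\Ext_{\mathcal A}^{s,s}(\F_2,H^*X)$. This is the part of the Adams $E_2$-term that contributes to $\pi^0(X)$.
\end{itemize}

\section{Concordance Classes of Smooth Structures}

Let $m\ge3$. The map $f\mapsto1+f$ identifies $\pi^0(P^m)$ with $[\CP^m,SF]$, whose group law becomes $f+g+fg$. For odd $n\le m$, let $s_{2n}(f)\in\Z_2$ be the Kervaire invariant of the normal map that $f$ defines over $\CP^n$. We use the following results of smoothing theory and surgery \cite{KS,Sul,Bru}; see also \cite[\S\S2--4]{Kas} and \cite[\S2]{HKX}.
\begin{itemize}
\item[(S1)] $\cC(\CP^m)$ is the subgroup of $[\CP^m,SF]$ on which all the $s_{2n}$ vanish.
\item[(S2)] A class $f$ is the normal invariant of a tangential homotopy equivalence $M_f\to\CP^m$ if and only if $m$ is even or $s_{2m}(f)=0$. Every manifold in the tangential homotopy type is some $M_f$.
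\item[(S3)] $M_f$ and $M_g$ are homeomorphic if and only if $s_{2n}(f)=s_{2n}(g)$ for all odd $n<m$. They are diffeomorphic if and only if $g\in\{f,C^*f\}$.
\end{itemize}

Localize at a prime $p$. Let $c$ be the fibre of the unit $S\to j$, where $j$ is the connective image-of-$J$ spectrum. At $p=2$, $j$ is the fibre of $\psi^3-1\colon ko\to bspin$. The map $\Omega_0^\infty S\to\Omega_0^\infty j$ has a section as a map of spaces \cite[Chapters~V and VIII]{May}. Hence $\pi_*c\subset\pi_*$, and
\[0\to c^0(P^m)\to\pi^0(P^m)\to j^0(P^m)\to0\]
is exact.

We have $KO^{-1}(P^m)=0$. The torsion of $KO^0(P^m)$ is zero, except for a $\Z_2$ on the top cell when $m\equiv1\pmod4$ \cite{Fuj}. Thus $j^0(P^m)$ is the $p$-part of this torsion, and
\begin{equation}\label{split}
\pi^0(P^m)_{(p)}=\begin{cases}c^0(P^m)\oplus\Z_2\{\eta\mu_{2m-1}[m]\}&\text{if $p=2$ and $m\equiv1\pmod 4$},\\ c^0(P^m)&\text{otherwise.}\end{cases}
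\end{equation}
The extra summand is the one found in \cite{FJ}. It lies in $\cC(\CP^m)$ and is fixed by $C^*$. We compute $c^0(P^m)$ from the exact sequence
\begin{equation}\label{les}
c^{-1}(P^{m-1})\to\pi_{2m}c\to c^0(P^m)\to c^0(P^{m-1})\xrightarrow{\partial_{m-1}}\pi_{2m-1}c.
\end{equation}

\subsection{Odd primes}
For odd $p$, (S1) and \eqref{split} give $\cC(\CP^m)_{(p)}=c^0(P^m)$ as sets.

\begin{proposition}\label{large}
Let $p$ be an odd prime, and let $m<(p-1)(p^2-p-1)$. Put $n=m+1$ and $t=\lceil n/(p^2-1)\rceil$. Then $\cC(\CP^m)_{(p)}\cong\Z_p$ if
\begin{equation}\label{good}
n>t(p^2-p-1)\qquad\text{and}\qquad p\nmid n+t .
\end{equation}
Otherwise $\cC(\CP^m)_{(p)}=0$.
\end{proposition}

\begin{proof}
For $1\le i\le r\le p-2$ put
\[\gamma=\beta_1^{i-1}\beta_{r-i+1}\in\pi_{2l}c,\qquad l=r(p^2-1)-ip.\]
By Toda \cite[Theorem~4.15]{Tod59}, $\gamma$ and $\alpha_1\gamma$ are nonzero. In degrees at most $2m+1$, these elements form an $\F_p$-basis of $\pi_*c$. Distinct values of $l$ differ by at least $p$.

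Since $\mathcal P^1x^a=ax^{a+p-1}$, the spectrum $P_a^{a+p-1}$ is a wedge of spheres and of the cone on $a\alpha_1$. We have $l-1\equiv-r-1\not\equiv0\pmod p$. Hence $\alpha_1\gamma[l+p-2]$ vanishes in $c^{-1}(P_{l-1}^{l+p-2})$. By induction on $m$, $c^{-1}(P^m)=0$ throughout our range.

By \eqref{les}, $\gamma[l]$ is therefore nonzero. It extends over $P^{l+p-2}$. It does not extend over $P^{l+p-1}$, because $l\not\equiv0\pmod p$ and $\alpha_1\gamma\ne0$. So $c^0(P^m)$ is $\Z_p$ if $l\le m\le l+p-2$ for one of our $l$, and is zero otherwise.

This condition says that, for some $r\le p-2$, the integer $r(p^2-1)-n$ lies strictly between $0$ and $rp$ and is prime to $p$. That forces $r=t$, and is then \eqref{good}. Conversely, the first inequality in \eqref{good} implies $t\le p-2$.
\end{proof}

\begin{lemma}\label{three}
Let $9\le m\le15$. For $m=10,11$, the odd part of $\cC(\CP^m)$ is $\Z_3$, generated by an extension of $\beta_1^2[10]$. For $m=13,14$ it is $\Z_3$, generated by an extension of $\beta_2[13]$. In the other cases it is zero.
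\end{lemma}

\begin{proof}
For $p\ge5$ we have $\pi_ic=0$ when $i<38$. For $p=3$, a basis of $\pi_*c$ through degree $31$ is
\[\beta_1,\ \alpha_1\beta_1,\ \beta_1^2,\ \alpha_1\beta_1^2,\ \beta_2,\ \alpha_1\beta_2,\ \beta_1^3,\]
in degrees $10,13,20,23,26,29,30$. As in the previous proof, each of $\beta_1[5]$, $\beta_1^2[10]$, $\beta_2[13]$ extends over exactly one more cell, and $\alpha_1\beta_1[6]=0$.

The class $\alpha_1\beta_1^2[11]$ extends over $P^{14}$, since $\alpha_1^2=0$. Thus \eqref{les} shows that $\beta_1^2[10]$ and $\beta_2[13]$ are nonzero. Both $\mathcal P^1x^{11}$ and $\mathcal P^1x^{13}$ are nonzero, so the obstruction to extending over $P^{15}$ is $\pm\beta_1^2\langle\alpha_1,\alpha_1,\alpha_1\rangle=\pm\beta_1^3$. Hence $\beta_1^3[15]=0$.
\end{proof}

\subsection{Kervaire invariants}
For the rest of this section all spectra are localized at $2$. The next lemma adapts Browder's method \cite{Brd}.

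\begin{lemma}\label{kerv}
Let $n$ be odd. There is a homomorphism $B\colon\pi^0(Z^n)\to\Z_8$ such that $B(f|Z^n)=4s_{2n}(f)$ for all $f\in\pi^0(P^n)$. It vanishes on elements of filtration at least $3$. For $n=9$ it also vanishes on multiples of $\sigma$.
\end{lemma}

\begin{proof}
Write $n=2r+1$. Then $\CP^n$ is the sphere bundle of a $3$-plane bundle $V$ over $\HP^r$, so $Z^n=\Sigma^{-1}\Th V$. The stable normal bundle of $\CP^n$ is $\pi^*\xi$, where $\xi=-(T\HP^r\oplus V)$, normalized to rank zero. Atiyah duality identifies the restriction $\pi^0(\CP^n_+)\to\pi^0(Z^n)$ with
\[\pi_{2n}\Th(\pi^*\xi)\to\pi_{2n}\Th\xi.\]
The normal map defined by $f$ has bordism class $1+f$.

The Wu class $v_{n+1}(\xi)$ vanishes, because it vanishes on $\CP^n$ and $\pi^*$ is injective. So $\Th\xi$ maps to the Wu bordism spectrum $W=MO\langle v_{n+1}\rangle$. Let $B$ be the composite with Brown's invariant $\pi_{2n}W\to\Z_8$ \cite{Brn}. Since $H^n(\CP^n;\F_2)=0$, Brown's invariant is zero on $\CP^n$. On the source of a normal map to $\CP^n$ it is four times the Arf invariant. This gives the stated formula.

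Let $Q$ be the cofibre of $W\to MO$, and let $K=K(\Z_2,n+1)$. The class $v_{n+1}$ induces a map $Q\to MO\wedge K$. Over each point of $BO$ it is the evaluation $\Sigma\Omega K\to K$. Its cofibre $D$ is therefore $(2n+1)$-connected, with $\pi_{2n+2}D=\Z_2$.

An element of $\pi_{2n}W$ of filtration at least $3$ is a composite of three maps that vanish in mod $2$ cohomology. Both $MO$ and $MO\wedge K$ are wedges of mod $2$ Eilenberg--Mac\,Lane spectra. The element thus lifts to $\Sigma^{-1}Q$, then to $\Sigma^{-2}D$, and the last lift can be taken to vanish in cohomology. By the Hurewicz theorem it is zero.

For $n=9$, the class $v_{10}$ vanishes on $BSpin$, so we may factor $\Th\xi\to W$ through $MSpin$. There $\sigma$ acts as zero.
\end{proof}

\subsection{The prime two}
We use the known structure of the stable stems \cite{Tod62,BMT}, \cite[Chapter~11]{BR}. Through degree $31$, the nonzero groups $\pi_ic$ are $\pi_6c=\Z_2\{\nu^2\}$, $\pi_8c=\Z_2$, $\pi_9c=\eta\,\pi_8c$, and the following.
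\[
\begin{array}{c|cccccccc}
i&14&15&16&17&18&19&20&21\\\hline
&\sigma^2,\ \kappa&\eta\kappa&\eta^*&\eta\eta^*,\ \nu\kappa&\nu^*&\bar\sigma&\kb&\sigma^3,\ \eta\kb
\end{array}
\]
\[
\begin{array}{c|ccccccc}
i&22&23&24&26&28&30&31\\\hline
&\nu\bar\sigma,\ \eta^2\kb&\nu\kb,\ \sigma\eta^*&\eta\sigma\eta^*&\nu^2\kb&\epsilon\kb&\theta_4&\eta\theta_4,\ \mathbf n
\end{array}
\]
The generators $\nu^*$, $\kb$, $\nu\kb$ have order $8$, and the others have order $2$. We need the relations
\begin{gather*}
\eta\sigma^2=\eta^2\kappa=\nu\eta^*=\eta\nu^*=\eta\bar\sigma=\sigma\kb=0,\qquad
\eta^2\eta^*=4\nu^*,\qquad\nu^2\kappa=4\kb,\\
\eta^3\kb=4\nu\kb,\qquad\langle\eta,\nu,\eta\rangle=\nu^2,\qquad\langle2\nu,\nu,\eta\rangle=\{\epsilon,\epsilon+\eta\sigma\}.
\end{gather*}
The classes $h_1h_4$, $h_2h_4$, $h_4^2$ detect $\eta^*$, $\nu^*$, $\theta_4$. The elements $\nu\theta_4$, $\mathbf n$, $\nu\mathbf n$, $\kappa\kb$ are nonzero, of filtrations exactly $4$, $5$, $6$, $8$.

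The $2$-line of $\Ext_{\mathcal A}(\F_2,\F_2)$ has as a basis the $h_ah_b$ with $a\le b\ne a+1$. The only relations among triple products are $h_ah_{a+1}=0$, $h_ah_{a+2}^2=0$ and $h_a^2h_{a+2}=h_{a+1}^3$ \cite{Ada}.

\begin{lemma}\label{e}
There is a class $e\in c^0(P_8^{15})$, pulled back from $\HP_4^7$, that restricts to $\eta^*$ on the bottom cell and satisfies $\partial_{15}e=\eta\theta_4$.
\end{lemma}

\begin{proof}
Let $T=\Sigma^{-16}\HP_4^7$, and let $q\colon S/2\to S^1$ be the collapse map of the Moore spectrum. We first extend the inclusion $S\to S/2$ to a map $U\colon T\to S/2$.

Write $K(\HP^\infty)=\Z[[y]]$, with $\psi^3y=y(y+3)^2$. The group $ko^0(T)$ has basis $y^4,2y^5,y^6,2y^7$, and the last three elements span $bspin^0(T)$. The stable operation $\psi^3$ on $T$ satisfies
\[(\psi^3-1)y^4=y^4\bigl((1+y/3)^8-1\bigr)=\tfrac83y^5+\tfrac{28}9y^6+\tfrac{56}{27}y^7 .\]
This is divisible by $2$ in $bspin^0(T)$, so $y^4$ gives a map $T\to j/2$.

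The obstructions to lifting this map to $S/2$ lie in $\pi_i(c/2)$ for $i=3,7,11$. Only $\pi_7(c/2)$ is nonzero, and $q$ maps it isomorphically onto $\pi_6=\Z_2$. The $4$-cell of $T$ is attached by $4\nu$, so on the $4$-skeleton $qU$ is an even multiple of $\nu$ on that cell. Its composite with the next attaching map lies in $2\pi_6=0$. Hence $U$ exists.

Extend $\eta^*$ to $\bar\eta\colon\Sigma^{16}S/2\to c$, and let $e$ be the pullback of $\bar\eta U$. Then $\partial_{15}e=\bar\eta\alpha$, where $\alpha\in\pi_{15}(S/2)$ is the composite of $U$ with the attaching map of the top cell of $\HP_4^8$. Since $Sq^{16}$ is nonzero on the bottom class of $\HP_4^8$, the element $\alpha$ is detected by $h_4$ on the bottom cell. Thus $\bar\eta\alpha$ is detected by $h_1h_4^2$, and is $\eta\theta_4$ or $\eta\theta_4+\mathbf n$.

Because $\nu\eta^*=0$, the map $\nu\bar\eta$ factors through $q$. So $\nu\bar\eta\alpha$ lies in $\pi_{20}c\cdot\pi_{14}=\{0,\kappa\kb\}$. This set does not contain $\nu(\eta\theta_4+\mathbf n)=\nu\mathbf n$.
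\end{proof}

Our starting point is \cite[Lemma~2.11, Theorem~2.13, Corollary~2.14, Theorem~4.6]{Kas}. These give
\begin{equation}\label{start}
c^0(P_7^8)=\Z_4\{g\},\qquad g|S^{14}=\sigma^2,\qquad2g=\eta^*[8],\qquad C^*g=-g,
\end{equation}
and show that this group maps isomorphically onto the kernel of $\partial_8$ in $c^0(P^8)$. For $m\ge9$, let $A_m\subset c^0(P^m)$ consist of the classes that vanish on $P^7$. It is the image of $c^0(P_8^m)$.

\begin{theorem}\label{two}\leavevmode
\begin{itemize}
\item[(i)] $A_m$ has index $2$ in $c^0(P^m)$ for $m=9,10$, and index $1$ for $m\ge11$.
\item[(ii)] $A_{11}=\Z_2\{e\}\oplus\Z_8\{v\}\oplus\Z_8\{k\}\oplus\Z_2\{w\}$. Conjugation negates $v$ and fixes $e,k,w$. Restriction gives
\[A_{10}=\Z_2\{e\}\oplus\Z_8\{v\}\oplus\Z_4\{k\},\qquad A_9=\Z_2\{e\}\oplus\Z_8\{v\}.\]
\item[(iii)] For $12\le m\le15$, restriction maps $A_m$ onto $\langle e,2v,w\rangle\subset A_{11}$. It is injective for $m\le14$. For $m=15$ its kernel is generated by $\theta_4[15]$.
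\item[(iv)] $s_{2n}$ vanishes on $A_m$ for $n\le13$, and $s_{18}$ vanishes on all of $c^0(P^9)$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{Step 1: the class $\sigma^2$.} The Hopf line bundle over $\CP^3$ has $J$-order $24$ \cite{AW}, so
\[P_8^{11}\simeq S^{16}\vee\Sigma^{16}P^3.\]
In $P^3$ the $4$-cell is attached to the bottom cell by $\eta$, and the $6$-cell is attached to the bottom cell by $2\nu$ (see \cite[proof of Lemma~2.5]{Kas}).

Let $\tau\colon P_8^m\to S^{15}$ be the connecting map of $P_7^m$. It is $\eta$ on $S^{16}$, and an odd multiple of $\nu$ on the bottom cell of $\Sigma^{16}P^3$. On the summand $\Sigma^{16}P^2$ we have $\eta\tau=\nu^2[10]$. We also have $\sigma\tau=0$ there, since $\sigma\nu=0$ and $\pi_{12}=0$. Hence, on $P_8^{10}$,
\begin{equation}\label{tau}
\sigma^2\tau=0,\qquad\eta\kappa\tau=4\kb[10].
\end{equation}

So $\sigma^2$ extends over $P_7^{10}$. It does not extend over $P_7^{11}$. Indeed, $H^*P_7^{11}$ has a quotient module with basis $x^7$ and $x^{11}=Sq^8x^7$, and $h_3\cdot h_3^2\ne0$. With \eqref{start}, this proves (i).

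\emph{Step 2: orders.} The group $c^{-1}(P^6)$ is generated by an $\eta$-multiple on the $8$-cell. It vanishes because $Sq^2x^3=x^4$. So $c^{-1}(P_7^m)$ maps onto $c^{-1}(P^m)$.

For $m\le11$, every class of degree $0$ or $-1$ on $P_8^{m-1}$ extends over $P_8^m$. This follows from the splitting above, since $\eta$ and $2\nu$ annihilate $\nu^*$ and $\bar\sigma$. By \eqref{tau}, $\eta\kappa$ extends over $P_7^9$, and its obstruction on $P_7^{10}$ is $4\kb$.

The kernel of $\pi_{2m}c\to c^0(P^m)$ is therefore $0$, $\langle4\kb\rangle$, $0$ for $m=9,10,11$. It follows that $A_{11}\to A_{10}\to A_9$ are onto, and that
\[|A_9|=16,\qquad|A_{10}|=64,\qquad|A_{11}|=256.\]

\emph{Step 3: the map $\partial=\partial_{11}$.} We name four classes in $c^0(P_8^{11})$:
\begin{itemize}
\item $e$ is the restriction of the class in Lemma~\ref{e};
\item $k$ is the pullback of $\kb$ from the top cell of $\HP_4^5$;
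\item $v$ is an extension of $\nu^*$ over $\Sigma^{16}P^3$;
\item $w=\nu\bar\sigma[11]$.
\end{itemize}
Together with $\eta^2\kb[11]$ they generate the group. We have $\partial e=\partial w=0$ and $\partial(\eta^2\kb[11])=4\nu\kb$. Moreover $\partial k$ is an odd multiple of $\nu\kb$.

By \eqref{tau}, the class $\sigma^2\tau\in c^1(P_8^{12})$ is pulled back from some $a\in c^1(P_{11}^{12})$. The restriction of $a$ to the bottom cell is nonzero by Step~1, and it is annihilated by $\eta$. So it is $\sigma^3$. Since $P_{11}^{12}\simeq\Sigma^8P_7^8$, we can write $a=\sigma g+b[12]$ with $b\in\pi_{23}c$. By \eqref{start},
\[2a=(\sigma\eta^*+2b)[12].\]
But $2\sigma^2\tau=0$, so $\sigma\eta^*+2b$ lies in the image of $\partial$. Hence $\partial$ is onto $\pi_{23}c$. After adding a multiple of $k$ to $v$, we may assume that
\begin{equation}\label{dv}
\partial v=\sigma\eta^*.
\end{equation}

The kernel of $\partial$ on $A_{11}$ has order $16$. It contains $e$, $2v$ and $w$. By Step~2 and restriction to $P^8$ and $P^9$, these generate a subgroup of order at least $16$. So the kernel is $\langle e,2v,w\rangle$, and $e,v,k,w$ generate $A_{11}$.

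\emph{Step 4: relations.} We claim that a class $z\in c^0(P_8^{11})$ is zero if it vanishes on $P_8^9$ and on $Z_9^{11}$, and $\partial z=0$.

The first condition gives $z=ak+b[11]$, with $a\in\Z$ and $b\in\pi_{22}c$. The class $k$ vanishes on $Z_9^{11}$. The top cell of $Z_9^{11}$ is attached by an even multiple of $\nu$, so $\pi_{22}c$ injects into $c^0(Z_9^{11})$. Thus $b=0$. Now $\partial z=0$ gives $8\mid a$, which proves the claim.

The claim applies at once to $2e$, which is pulled back from $\HP_4^5$.

It also applies to $8v$. On $Z_9^{11}$, the class $4v$ differs by an element of $\pi_{22}c$ from $\eta^*u$, where $u$ extends $\eta^2$. Here $2u$ comes from $\pi_6$ on the top cell, and $\eta^*\nu^2=0$. So $8v$ vanishes on $Z_9^{11}$.

Finally it applies to $v+C^*v$. Represent $C$ by the antipodal map of the $S^2$-bundle $\pi$. It has degree $-1$ on both cells of $Z_9^{11}$, and $\pi_4=0$, so $1+C$ is null there. On $P_8^9$ we have $v=\nu^*[9]$, which $C^*$ negates. Also $\partial(v+C^*v)=2\sigma\eta^*=0$.

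Thus $2e=8v=8k=2w=0$ and $C^*v=-v$. The classes $e$ and $k$ are fixed because $\pi C\simeq\pi$, and $w$ is fixed because it is a top-cell class of order two. Comparison with the orders in Step~2 proves (ii).

\emph{Step 5: higher cells.} Let $\tau'\colon P_{12}^m\to S^{23}$ be the connecting map of $P_{11}^m$. Multiples of $\tau'$ pull back to zero on $P^m$. On $P_{12}^{13}=S^{24}\vee S^{26}$, its components are $\eta$ and an odd multiple of $\nu$. Multiplying by $\sigma\eta^*$ and by $\nu\kb$ shows that $\eta\sigma\eta^*[12]=0$ and $\nu^2\kb[13]=0$.

The top cell of $P_{12}^{14}$ is attached to $S^{24}$ by a multiple of $\nu$, and to $S^{26}$ by $\eta$. Since $\pi_5=0$, the map $\tau'$ is a sum of extensions of its two components over the corresponding two-cell quotients. The product of $\nu$ with the first extension comes from $\pi_8$, which has exponent two. The product of $2\nu$ with the second comes from $\langle2\nu,\nu,\eta\rangle$. Hence $2\nu\kb\tau'=\epsilon\kb[14]$, and this class vanishes on $P^{14}$.

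As $\pi_{25}c=\pi_{27}c=\pi_{29}c=0$, the sequence \eqref{les} now gives (iii).

\emph{Step 6: Kervaire invariants.} In stems $18$, $22$, $26$, the only nonzero element of the $2$-line is $h_2h_4$. The class $h_2h_4x^9$ vanishes in $\mathcal E^2(Z^9)$, since $Sq^4x^7=x^9$. So elements of $A_m$ have filtration at least $3$ on $Z^n$ for $n\le13$, and Lemma~\ref{kerv} applies.

Any class in $c^0(P^9)$ restricts on $Z^9$ to a class from $Z_7^9$, with bottom component $0$ or $\sigma^2$. Since $\sigma$ extends over $Z_7^9$, this restriction is a multiple of $\sigma$ plus a top-cell class. Both are annihilated by $B$. This proves (iv).
\end{proof}

\begin{remark}
Step~2 and \eqref{split} show that $\Theta_{18}\to\cC(\CP^9)$ is injective. This disagrees with \cite[\S3.1]{BK}, where $4\nu^*$ is said to be killed by the class $2\sigma$ on the $6$-cell. That computation adds two brackets, each of them twice an odd multiple of $\nu^*$, so it depends on their signs.

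One can see directly that the sum is zero. Twice a generator of $\pi_7SO$ extends over $\Sigma(\CP^8/\CP^2)$: its first obstruction vanishes, and the one in $\pi_{16}SO$ can be removed using $Sq^2x^7=x^8$. It then extends over $\Sigma(\CP^9/\CP^2)$, because $\pi_{18}SO=0$. Composing with $SO\to SF$ extends $2\sigma$.
\end{remark}

\section{Diffeomorphism Classification of Manifolds Homeomorphic to $\CP^m$}

By (S1) and (S3), $N(m)$ is the number of orbits of $C^*$ on $\cC(\CP^m)$. In particular $N(m)\ge\frac12|\cC(\CP^m)|$, and $N(m)\ge2$ whenever this group is nonzero.

\begin{proof}[Proof of Theorem A(1)]
Put $n=m+1$, $X=n^{1/3}$, $L=\log X$ and $u=X/(18L)$. Then $X\ge10^7$ and $L>16.1$. Proposition~\ref{large} applies to every prime $p$ in the interval $I=(X+2,X+u]$. We show that one of these primes satisfies \eqref{good}.

To each such $p$ attach the integer
\[T=t+2p=\Bigl\lceil\frac n{p^2-1}+2p\Bigr\rceil.\]
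The function $X^3/y^2+2y$ has its minimum $3X$ at $y=X$, and its second derivative is at most $6/X$ for $y\ge X$. So $T$ lies in $[3X,\,3X+3u^2/X+2]$, and takes at most $3u^2/X+3$ values.

Fix a value of $T$. A prime that fails the second condition of \eqref{good} divides $n+T$. There are at most two such primes, since $n+T<(X+2)^3$.

Now suppose that $p<p'$ have this value of $T$, and that $p'$ fails the first condition. Then
\[\frac n{p'^2-p'-1}+2p'\le T<\frac n{p^2-1}+2p+1 .\]
The left side is an increasing function of $p'$ on $I$. Replacing $p'$ by $p+2$ therefore gives
\[3<\frac{n(3p+2)}{(p^2-1)(p^2+3p+1)},\]
which is false because $n<(p-1)^3$. So at most one prime with this value of $T$ fails the first condition.

In total, at most $9u^2/X+9=X/(36L^2)+9$ primes in $I$ fail \eqref{good}.

Dusart \cite[Theorem~4.2]{Dus} proved that Chebyshev's function satisfies $|\vartheta(y)-y|<0.2\,y/\log^2y$ for $y\ge3\,594\,641$. Hence the number of primes in $I$ is at least
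\[\frac{u-0.401X/L^2}{1.001L}-2>0.03\,\frac X{L^2}-2 .\]
Since $X/L^2>38000$, this exceeds $X/(36L^2)+9$.
\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Keep $n=m+1$ and $X=n^{1/3}$. Fix $1<a<b\le2a$, and let $I=[aX,bX]$. We use a result of Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite[Proposition~1.13]{MRSTT}. It implies that, for real $M_1,M_2=O(X^3)$,
\[\sum_{p\in I}e^{2\pi i(M_1/p+M_2/p^2)}=\int_Ie^{2\pi i(M_1/y+M_2/y^2)}\frac{dy}{\log y}+O\Bigl(\frac X{\log^2X}\Bigr).\]
Take $(M_1,M_2)=(rn,sn)$, for a fixed nonzero $(r,s)\in\Z^2$. For large $n$, the derivative of the phase is monotone and bounded away from zero on $I$. So the integral is $O(1)$. By Weyl's criterion, the points $(n/p,n/p^2)$ with $p\in I$ become equidistributed modulo $\Z^2$ as $n\to\infty$.

Fix $\delta>0$. Suppose that the fractional part $\phi$ of $-n/p^2$ and the number $n/p$ satisfy
\[\delta\le\phi\le b^{-3},\qquad\operatorname{dist}(n/p+a^{-3},\Z)>a^{-3}-b^{-3}+\delta .\]
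Put $t=\lceil n/p^2\rceil=O(X)$. For large $n$,
\[0<t(p^2-1)-n=p^2\phi-t<p^2b^{-3}\le n/p\le tp .\]
Hence $t=\lceil n/(p^2-1)\rceil$, and the first condition of \eqref{good} holds. The second holds because
\[(n+t)/p=n/p+n/p^3+O(1/p)\]
is not an integer. So $p$ divides $|\cC(\CP^m)|$, by Proposition~\ref{large}.

The proportion of such primes in $I$ is at least $b^{-3}-2(a^{-3}-b^{-3})-3\delta-o(1)$. Also $\sum_{p\in I}\log p\sim(b-a)X$. Sum over a partition of a compact subinterval of $(1,\infty)$, and let the mesh and $\delta$ tend to zero. Exhausting $(1,\infty)$ by such intervals gives
\[\liminf_{m\to\infty}\frac{\log|\cC(\CP^m)|}X\ge\int_1^\infty\frac{da}{a^3}=\frac12.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem B]
For $m=9,10$, a class of $c^0(P^m)$ outside $A_m$ restricts to $\sigma^2[7]$, so it has $s_{14}=1$. Also $s_{30}(\theta_4[15])=1$. By (S1) and Theorem~\ref{two}, the intersection of $\cC(\CP^m)$ with $c^0(P^m)$ is therefore $A_m$ for $m\le14$. For $m=15$ it maps isomorphically onto $A_{14}$.

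To this we add the summand in \eqref{split} for $m=9,13$, and the odd part from Lemma~\ref{three}. Conjugation fixes $\beta_1^2[10]$ and negates $\beta_2[13]$. All these classes vanish on $P^7$, so their products vanish for $m\le15$, and the group law is addition. This gives the groups and actions in the table.

Negation has $3$, $5$, $7$ orbits on $\Z_4$, $\Z_8$, $\Z_{12}$. Multiplying by the order of the remaining summands gives $N(m)$.
\end{proof}

\begin{remark}
For $m\le8$, manifolds with opposite normal invariants are diffeomorphic \cite[Theorem~B]{Kas}. This fails for $m=10$. There $k$ has order $4$ and is fixed by $C^*$, so $M_k$ and $M_{-k}$ are not diffeomorphic.
\end{remark}

\section{The Tangential Homotopy Type of $\CP^m$}

We again localize at $2$. For $X=P^m$ or $Z_l^n$, the groups $\mathcal E^0(X)$ and $\mathcal E^1(X)$ vanish for degree reasons. So each $f\in\pi^0(X)$ determines a natural class $z(f)\in\mathcal E^2(X)$. This class is zero exactly when $f$ has filtration at least $3$.

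\begin{lemma}\label{seventeen}
Every $f\in\pi^0(P^{17})$ satisfies $s_{30}(f)=0$.
\end{lemma}

\begin{proof}
By \eqref{split} and Theorem~\ref{two}(i), we may assume that $f\in c^0(P_8^{17})$. Its restriction to $P_8^{11}$ is killed by $\partial_{11}$. By Step~3 of that proof and \eqref{dv}, this restriction involves $v$ with an even coefficient. The classes $e$ and $k$ vanish on $Z_9^{11}$. So $f$ restricts to an even multiple of $\nu^*$ on the bottom cell of $Z_9^{17}$.

The $2$-line vanishes in stems $22$ and $26$. Hence
\[f|Z_9^{15}=\varepsilon\,\theta_4[15]+f',\]
where $f'$ has filtration at least $3$ and $\varepsilon\in\{0,1\}$. By Lemma~\ref{kerv}, $\varepsilon=s_{30}(f)$.

In stems $18,22,26,30$, the $3$-line is spanned by $h_0h_2h_4$ and $h_0h_4^2$. Let $\omega\in\Ext^1_{\mathcal A}(\F_2,H^*Z_9^{17})$ be the class of the extension $H^*Z_7^{17}$. It restricts to $h_2$ on the bottom cell. So $\mathcal E^3(Z_9^{15})$ is spanned by $h_0h_4\omega$ and $h_0h_4^2x^{15}$. Both lift to $\mathcal E^3(Z_9^{17})$, the second because $h_2h_4^2=0$.

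Let $\varphi$ be the attaching map of the top cell of $Z_9^{17}$. Composition with $\varphi$ induces the connecting homomorphism on $\mathcal E^3(Z_9^{15})$, which we have just shown to be zero. Thus $f'\varphi$ has filtration at least $5$.

On the other hand, $Sq^4x^{15}=x^{17}$. So $\theta_4[15]\varphi$ is an odd multiple of $\nu\theta_4$, and has filtration exactly $4$. Since $f\varphi=0$, we conclude that $\varepsilon=0$.
\end{proof}

\begin{proposition}\label{rigid}
Let $n<m$ with $n$ odd, and let $f\in\pi^0(P^m)$ satisfy $s_{2n}(f)\ne0$. Then either $n=7$ and $m\in\{8,9,10\}$, or $(n,m)=(2^b-1,2^b)$ for some $b\ge2$.
\end{proposition}

\begin{proof}
Put $z=z(f)$. By Lemma~\ref{kerv},
\begin{equation}\label{nonzero}
z|Z^n\ne0.
\end{equation}
Let $l\le n$ be least with $z|P^l\ne0$. Then $z$ lifts to $\mathcal E^2(P_l^m)$. Its restriction to the bottom cell is a class $\alpha=h_ah_b$, where
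\[1\le a\le b\ne a+1,\qquad l=2^{a-1}+2^{b-1}-1.\]
We call $\alpha x^l$ the leading term of $z$.

Suppose that $l$ is even. Then $a=1$, and $h_1h_bx^l$ is the boundary of $h_bx^{l-1}$. It is therefore zero in $\mathcal E^2(P^l)$, contrary to the choice of $l$.

So $l$ is odd. Since $l<m$ and $Sq^2x^l=x^{l+1}$, we have $h_1\alpha=0$. By the relations among triple products, $\alpha$ is $h_2^2$, $h_3^2$, or $h_2h_b$ with $b\ge4$.

\emph{Case $\alpha=h_2^2$.} Here $l=3$. The module $H^*P_3^5$ has a quotient with basis $x^3$ and $x^5=Sq^4x^3$. As $h_2^3\ne0$, we get $(n,m)=(3,4)$.

\emph{Case $\alpha=h_3^2$.} Here $l=7$. The quotient of $H^*P_7^{11}$ used in Step~1 above gives $m\le10$. Theorem~\ref{two}(iv) and \eqref{split} exclude $n=9$. So $n=7$.

\emph{Case $\alpha=h_2h_b$, $b\ge4$.} Put $d=2^{b-1}$, so that $l=d+1$, and let $m'=\min(m,2d-1)$. Since $Sq(x^d)=x^d+x^{2d}$, the element $x^d$ spans a submodule of $H^*P^{m'}$. It gives a class
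\[u=h_1h_bx^d\in\mathcal E^2(P^{m'}).\]
As $d$ is even, $u$ restricts to zero on $Z^r$ for every odd $r\le m'$.

In $H^*P_d^{d+1}$, the boundary of $h_bx^{d-1}$ is $h_1h_bx^d+h_2h_bx^{d+1}$. Hence $z-u$ vanishes on $P^{d+1}$. If $z-u$ is nonzero on $P^{m'}$, its leading term is $h_{a'}h_bx^{l'}$, with $3\le a'\le b$ and $l'$ odd. Then $h_1h_{a'}h_b\ne0$, which forces $l'=m'$.

It follows that $z|Z^r=0$ for all odd $r<m'$. By \eqref{nonzero} we have $n\ge m'$, so $m\ge2d$ and $m'=2d-1$. Thus, for some $\varepsilon\in\F_2$,
\begin{equation}\label{form}
z|P^{2d-1}=u+\varepsilon h_b^2x^{2d-1}.
\end{equation}

We compute the boundary of this class in the trivial module $H^*P_{2d}^{2d+1}$. We use
\[Sq^{2d}x^d=x^{2d},\qquad Sq^2x^{2d-1}=x^{2d},\qquad Sq^4x^{2d-1}=x^{2d+1}.\]
The boundary is
\[(1+\varepsilon)h_1h_b^2x^{2d}+\varepsilon h_2h_b^2x^{2d+1}.\]
Since $h_1h_b^2\ne0$ and $m\ge2d$, we get $\varepsilon=1$.

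If $m=2d$, then $n=2d-1$, as required. If $m>2d$, then $h_2h_b^2=0$, so $b=4$ and $m\ge17$. By \eqref{form}, the class $f-\theta_4[15]$ then has filtration at least $3$ on $Z^{15}$. So $s_{30}(f)=1$, contradicting Lemma~\ref{seventeen}.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Proposition~\ref{rigid}, for each $m$ at most one of the invariants $s_{2n}$ with $n<m$ can be nonzero. Part (1) follows from (S3). The proposition also shows that an exceptional $m$ is $9$, $10$ or a power of two.

The values $4$ and $8$ are exceptional by \cite[Theorem~C]{Kas}.

For $m=16$, consider $e+\theta_4[15]$. By Lemma~\ref{e}, its image under $\partial_{15}$ is $\eta\theta_4+\eta\theta_4=0$. So it extends to a class $f$ on $P^{16}$. Since $e$ vanishes on $Z^{15}$, we have $s_{30}(f)=1$. Thus $16$ is exceptional, by (S2) and (S3).

For $m=9,10$, every class has zero surgery obstruction; for $m=9$ this uses Theorem~\ref{two}(iv). By Theorem~\ref{two}(i), the classes with $s_{14}=1$ form a single coset of $\cC(\CP^m)$. So $9$ and $10$ are exceptional, which completes (2).

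By Theorem~B, this coset has $32$ elements for $m=9$ and $192$ for $m=10$. The $2$-primary component of each element restricts to $\pm g$ on $P^8$. Since $C^*g=-g\ne g$, conjugation acts freely on the coset. Part (3) follows from (S3).
\end{proof}

\begin{remark}\label{open}
Suppose that $m=2^b\ge32$ is exceptional. By \eqref{form}, there is then a stable map $\CP^m\to S^0$ whose restriction to $\CP^{m-1}$ is detected by
\[h_1h_bx^{m/2}+h_b^2x^{m-1}.\]
This class does extend to $\mathcal E^2(P^m)$. The remaining question is whether the extension survives the Adams spectral sequence. The class is not supported on a single cell, so the answer does not follow formally from the existence or non-existence of $\theta_b$.
\end{remark}

\end{document}
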